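\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
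\numberwithin{equation}{section}

\title[Monodromy of subvarieties]{Monodromy of subvarieties of moduli spaces of curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be an irreducible subvariety of codimension at most $g-2$ in the moduli stack of smooth curves of genus $g$ over an algebraically closed field of characteristic $p>0$. We prove that the geometric monodromy of the universal curve over $Z$ is open in $\prod_{\ell\ne p}\Sp_{2g}(\Z_\ell)$, and that it remains open when the $p$-adic Tate module is included. The bound on the codimension is optimal for every $g$ and $p$. For divisors, Luo and Watanabe proved Zariski density at each $\ell\neq p$ by finding a degeneration of toric rank one. We instead degenerate the family as far as possible. The local monodromy then gives a large space of quadratic forms on the homology of a graph, and a linear version of Kneser's theorem shows that the Jordan algebra they generate contains an element of rank one.
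\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In what codimension can the algebraic monodromy group of the universal curve first become smaller than the symplectic group? For $g\geq3$ this does not happen in codimension one. Over $\C$, Hain showed that a family dominating a divisor in moduli has monodromy with open closure in $\Sp_{2g}(\widehat\Z)$ \cite[Thm.~1]{Hain}. In characteristic $p$, Luo and Watanabe recently proved that such a family has Zariski dense $\ell$-adic monodromy for each $\ell\neq p$ \cite[Thm.~6.5]{LW}. We show that the answer to the question is $g-1$. Below this codimension we prove that the monodromy is open, at all primes simultaneously.

Fix an algebraically closed field $k$ of characteristic $p>0$ and an integer $g\geq2$. A \emph{family} is a smooth proper curve $C\to S$ with geometrically connected fibers of genus $g$ over a smooth integral $k$-variety. Its \emph{number of moduli} is the dimension of the image of $S$ in the coarse moduli space $M_g$. Put $K=k(S)$ and $G_K=\Aut(\overline K/K)$, and let $J$ be the Jacobian of $C_{\overline K}$. For every prime $\ell$, including $p$, the group $G_K$ acts on $T_\ell=\varprojlim J[\ell^n](\overline K)$. The rank of $T_p$ is the $p$-rank of $J$.

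\medskip
\noindent\textbf{Theorem~\ref{thm:main} (Open monodromy).}
\emph{If a family of curves of genus $g$ has at least $2g-1$ moduli, then $\End(J)=\Z$ and the homomorphism}
\[
 G_K\longrightarrow \GL(T_p)\times\prod_{\ell\neq p}\Sp(T_\ell)
\]
\emph{has open image.}
\medskip

For subvarieties of moduli stacks this takes the following form.

\medskip
\noindent\textbf{Corollary~\ref{cor:main} (The optimal codimension).}
\emph{Let $n\geq0$, and let $\cM$ be $\cM_{g,n}$ or a connected finite \'etale cover of it. Let $E$ be a smooth integral $k$-variety dominating an integral closed substack of $\cM$ of codimension at most $g-2$. Then the image of $\pi_1(E)$ in $\prod_{\ell\neq p}\Sp_{2g}(\Z_\ell)$ is open. On the other hand, $\cM$ has an integral closed substack of codimension $g-1$ over which the monodromy is not Zariski dense for any $\ell\neq p$.}
\medskip

The substack in the last sentence parametrizes double covers of elliptic curves. We do not classify the other possible exceptions in codimension $g-1$, and we do not bound the index of the image.

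Over $\C$, Ciliberto, van der Geer, and Teixidor i Bigas proved that a family with $\End(J)\neq\Z$ has at most $2g-2$ moduli \cite{CGT}. Theorem~\ref{thm:main} contains the same bound in characteristic $p$. There, Urbanik and Yang have treated the locus of Jacobians that split off an elliptic curve by an isogeny of degree prime to $p$ \cite[Thm.~5.14]{UY}. The endomorphism ring does not in general determine the monodromy group. In higher codimension the latter has been computed for particular subvarieties. Notably, Achter and Pries found the exact integral monodromy of the components of the $p$-rank strata \cite{AP}. Our theorem assumes nothing about a subvariety except its dimension.

The proof in \cite{LW} has two geometric inputs: simplicity of $J$, and a degeneration of toric rank one. In Section~\ref{sec:simple} we prove simplicity in the optimal range. We apply the tangent-space argument of \cite{CGT} and \cite[\S3]{LW} to a quotient of $J$ in place of an endomorphism, which makes ordinarity unnecessary. The second input rests on the ampleness of divisors in the Satake compactification, and needs a replacement in higher codimension.

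In Section~\ref{sec:degeneration} we degenerate the family until it reaches a complete subvariety of a toroidal boundary stratum, and we bound the dimension of that subvariety. The remaining moduli appear as independent commuting nilpotent elements of the monodromy Lie algebra. These are quadratic forms on the homology of a dual graph. They may all have large rank, but Section~\ref{sec:graphs} shows that they generate a form of rank one under the Jordan product. In Section~\ref{sec:proof} we realize this form in the monodromy Lie algebra. Zariski density then follows by arguments of Zarhin \cite{ZarhinBig} and Luo--Watanabe. Openness follows from theorems of Cadoret, Hui, and Tamagawa \cite{CHT} and of D'Addezio \cite{DA1,DA2}.

Linear conditions on the same quadratic forms occur in Bainbridge and M\"oller's work on the boundary of the real multiplication locus \cite{BM}. Our choice of degeneration is modeled on tropical compactifications \cite{Tevelev}.

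\section{Moduli spaces and monodromy}\label{sec:prelim}

This section collects standard facts. All moduli spaces are taken over $k$. Fix $m\geq3$ prime to $p$, and let $\cM_g[m]$ and $\cA_g[m]$ be the fine moduli schemes of curves and of principally polarized abelian varieties with full symplectic level $m$. Fix a prime $\ell\neq p$ and a trivialization of $\Z_\ell(1)$. For a family $C\to S$, put $V_\ell=T_\ell\otimes\Q$, and let $\fg\subset\mathfrak{sp}(V_\ell)$ be the Lie algebra of the Zariski closure of the image of $G_K$. It is semisimple \cite[Cor.~1.3.9 and Cor.~3.4.13]{WeilII}.

\subsection{Change of base}\label{ss:base}

If $K'/K$ is finitely generated, the image of $G_{K'}\to G_K$ is open. The map is surjective if $K'$ is obtained by enlarging the algebraically closed field of constants; see \cite[\S2]{LW}. Thus $\fg$ and the openness of the monodromy image are unaffected if we enlarge $k$ or replace $S$ by a smooth variety dominating it. The same holds for $\End(J)$ and for the number of moduli.

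If the family has $d$ moduli, a finite \'etale cover of $S$ dominates an integral closed subvariety $Z\subset\cM_g[m]$ of dimension $d$. We may therefore replace the family by the pullback of the universal curve to any smooth variety dominating $Z$.

\subsection{Local monodromy of stable curves}\label{ss:local}

Let $\Gamma$ be a finite connected graph with oriented edges, and put $H=H_1(\Gamma,\Q)$. The coefficient of an edge $e$ is a linear form $\gamma_e\in H^\vee$. We write $\gamma_e^2$ for the bilinear form $(x,y)\mapsto\gamma_e(x)\gamma_e(y)$.

Suppose that $S=\overline S\setminus B$, where $\overline S$ is smooth and $B$ is a strict normal crossings divisor, and that $C$ extends to a stable curve over $\overline S$. For $w\in\overline S(k)$, let $\Gamma_w$ be the dual graph of the fiber, and put $H_w=H_1(\Gamma_w,\Q)$. The node $e$ has a formal equation $xy=t_e$, where $t_e$ is a unit times a nonconstant monomial in the equations of the components of $B$ through $w$. For each such component $B'$, put
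\begin{equation}\label{eq:phi}
 \phi_{B'}=\sum_e\ord_{B'}(t_e)\,\gamma_e^2 .
\end{equation}

The torus in the generalized Jacobian at $w$ has rational cocharacter space $H_w^\vee$. Its Tate module gives an injection $\iota$, and transposition by the Weil pairing gives a surjection $\pi$:
\[
 H_w^\vee\otimes\Ql\xrightarrow{\ \iota\ }V_\ell\xrightarrow{\ \pi\ }H_w\otimes\Ql,
 \qquad \pi\iota=0 .
\]
View a symmetric bilinear form $\phi$ as a map $H_w\to H_w^\vee$, and put $N(\phi)=\iota\phi\pi$. The map $N$ is injective, and $N(\phi)N(\psi)=0$. By the Picard--Lefschetz formula, the local monodromy at $w$ is tame, and for a suitable choice of sign the generator attached to $B'$ acts as $1+N(\phi_{B'})$; see \cite[Exp.~IX, \S\S9 and~12]{SGA7} and \cite[Ch.~III]{FC}. In particular, $N(\phi_{B'})\in\fg$.

\subsection{Complete families of compact type}

The following bound goes back to Diaz \cite{Diaz}. We recall why it holds in characteristic $p$.

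\begin{lemma}\label{lem:diaz}
Let $2h-2+n>0$. A complete subvariety $Y\subset\overline M_{h,n}$ consisting of curves of compact type has dimension at most $2h-3+n$.
\end{lemma}

\begin{proof}
This is clear for $h=0$. For $h=1$ it holds because the $j$-invariant is constant on $Y$. For $h\geq2$, we forget the markings and assume $n=0$. If $Y\subset M_h$, then $\dim Y\leq h-2$ by Looijenga's theorem \cite{Looijenga}, which is valid in every characteristic. Otherwise $Y$ meets a boundary divisor $\Delta_i$ with $0<i<h$. This divisor is $\Q$-Cartier and is a finite image of $\overline M_{i,1}\times\overline M_{h-i,1}$. Induction on $h$ gives $\dim Y-1\leq(2i-2)+(2h-2i-2)$.
\end{proof}

\section{Geometric simplicity of the generic Jacobian}\label{sec:simple}

\begin{proposition}\label{prop:simple}
If $J$ is not simple, the family has at most $2g-2$ moduli.
\end{proposition}

\begin{proof}
We may assume that $S$ is the smooth locus of $Z\subset\cM_g[m]$. A nonzero proper abelian subvariety of $J$ is the image of an endomorphism. It is therefore defined over a finite separable extension of $K$ \cite[Thm.~3.19]{Conrad}. Take the quotient by this subvariety. After replacing $S$ by an integral variety \'etale over it, we obtain a smooth surjection from the relative Jacobian onto an abelian scheme $Q/S$ of relative dimension $a$, with $0<a<g$. We may also assume that $C\to S$ has a section. The Abel map then gives an $S$-morphism $u\colon C\to Q$.

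Fix $s\in S(k)$. Let $U=u^*H^0(Q_s,\Omega^1)$, and let $V\subset H^0(C_s,\Omega^1)$ be the annihilator of $u^*H^1(Q_s,\mathcal O)$ under Serre duality. Smoothness of the quotient map gives $\dim U=a$, and clearly $\dim V\geq g-a$. The Kodaira--Spencer classes of $C$ and $Q$ are compatible with $u$. Thus, for $\xi\in T_sS$ and $\omega\in H^0(Q_s,\Omega^1)$,
\[
 \operatorname{KS}_C(\xi)\smile u^*\omega
 =u^*\bigl(\operatorname{KS}_Q(\xi)\smile\omega\bigr).
\]
It follows that the span $UV\subset H^0(C_s,(\Omega^1)^{\otimes2})$ of the products annihilates the image of $\operatorname{KS}_C$. This image has dimension $\dim Z$, since $S\to\cM_g[m]$ is unramified.

At a point of $C_s$, the nonzero elements of $U$ have $a$ distinct orders of vanishing, and those of $V$ have at least $g-a$. The sum of these two sets of integers has at least $g-1$ elements. Hence $\dim UV\geq g-1$, and $\dim Z\leq(3g-3)-(g-1)$.
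\end{proof}

\begin{lemma}\label{lem:sharp}
For every $g\geq2$ and every $p$, there is a family with $2g-2$ moduli for which $J$ contains an elliptic curve.
\end{lemma}

\begin{proof}
Let $A$ be an elliptic curve with origin $o$, and put $L=\mathcal O_A((g-1)o)$. Consider the curves $y^2+ay+b=0$ in the total space of $L$, where $a\in H^0(L)$ and $b\in H^0(L^2)$. A general such curve is smooth. Indeed, for $p\neq2$ the section $a^2-4b$ has simple zeros. For $p=2$ the section $a$ has simple zeros, and a general $b$ satisfies $(a')^2b\neq(b')^2$ at each of them. The curve is then a connected separable double cover of $A$ of genus $g$.

The triples $(A,a,b)$ depend on $1+(3g-3)$ parameters. A curve of genus $g$ has finitely many involutions, and only finitely many automorphisms of the curve $A$ preserve the class of $L$. Thus the curve determines the triple up to finitely many choices and the $g$-dimensional group of substitutions $y\mapsto ty+c$, with $t\in k^\times$ and $c\in H^0(L)$. There are therefore at least $2g-2$ moduli, and equality follows from Proposition~\ref{prop:simple}.
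\end{proof}

\section{Quadratic forms on dual graphs}\label{sec:graphs}

In this section we give a numerical criterion for a space of forms such as \eqref{eq:phi} to generate a form of rank one.

\subsection{Edges and blocks}

Let $\Gamma$ and $H$ be as in Subsection~\ref{ss:local}, and put $b=\dim H$. We have $\gamma_e=0$ exactly when $e$ is a bridge. The other edges are partitioned into \emph{blocks}, two edges being in the same block if they lie on a common circuit. In particular, a loop is a block. The space $H$ is the direct sum of the first homology groups of the blocks. Let $\mu$ be the number of blocks, and $\mu_v$ the number containing a vertex $v$. The incidence graph of vertices and blocks is a forest, so
\begin{equation}\label{eq:blocks}
 \sum_v\max(\mu_v-1,0)\leq\mu-1\qquad\text{if }b>0 .
\end{equation}
Choose a set $\Sigma$ of edges containing one representative for each distinct nonzero form $\gamma_e^2$. The following facts are well known.

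\begin{lemma}\label{lem:graph}
\begin{enumerate}
\item[(i)] The forms $\gamma_e^2$, for $e\in\Sigma$, are linearly independent.
\item[(ii)] If $I\subset\Sigma$ and the $\gamma_e$ with $e\in I$ span a space of dimension $\rho\geq2$, then $|I|\leq3\rho-3$.
\item[(iii)] One has $|\Sigma|\leq3b-2\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For nonempty $I\subset\Sigma$, let $\Gamma_I$ be obtained by collapsing all edges outside $I$. The map $H\to H_1(\Gamma_I,\Q)$ is surjective, so the first Betti number of $\Gamma_I$ is the dimension $\rho$ of the span of the $\gamma_e$, $e\in I$. A cut of $\Gamma_I$ with one or two edges would give $\gamma_e=0$ or $\gamma_e=\pm\gamma_{e'}$. Hence every cut has at least three edges.

If $\Gamma_I$ has one vertex, then $|I|=\rho$. Otherwise all valences are at least three, and $|I|\leq3\rho-3$. This proves (ii), and shows that $|I|\leq3\rho-2$ in every case. Summing over the blocks gives (iii).

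For (i), take $I=\Sigma$ and $e\in\Sigma$. There are circuits $x,y$ in $\Gamma_\Sigma$ whose only common edge is $e$. If $e$ is a loop, take $x=y=e$; otherwise apply Menger's theorem to its endpoints in $\Gamma_\Sigma\setminus e$. Among the given forms, only $\gamma_e^2$ is nonzero on a pair of lifts of $x$ and $y$ to $H$.
\end{proof}

\subsection{Products of subspaces}

Give $\C^n$ the coordinatewise product. For subspaces $U,V$, write $UV$ for the span of the products of their elements. A subspace has \emph{full support} if it lies in no coordinate hyperplane. Its invertible elements are then Zariski dense in it. We need the analogue of Kneser's theorem due to Mirandola and Z\'emor \cite[Thm.~3.3]{MZ}, and we include their argument in the case used here.

\begin{lemma}\label{lem:kneser}
Let $U,V\subset\C^n$ have full support. There is a partition $\{1,\ldots,n\}=\coprod_jI_j$ such that the projections $U_j,V_j$ to $\C^{I_j}$ satisfy
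\[
 UV=\bigoplus_jU_jV_j,\qquad \dim U_jV_j\geq\dim U_j+\dim V_j-1 .
\]
\end{lemma}

\begin{proof}
The stabilizer $\{z:zM\subset M\}$ of a subspace $M$ is a unital subalgebra of $\C^n$. It is thus spanned by the indicator functions of a partition. Take the partition attached to $UV$. Restricting to one part, we may assume that the stabilizer of $UV$ is $\C$.

Fix an invertible $x\in U$. Consider the pairs of subspaces $(A,M)$ with
\[
 1\in A,\qquad xV\subset M,\qquad AM\subset UV,\qquad \dim A+\dim M=\dim U+\dim V .
\]
One such pair is $(x^{-1}U,xV)$. Choose one, $(A_x,M_x)$, with $\dim A_x$ minimal. For invertible $y\in M_x$, the pair $(A_x\cap y^{-1}M_x,\ M_x+yA_x)$ has the same properties, so $yA_x\subset M_x$. Such elements $y$ span $M_x$, and hence $A_x$ lies in the stabilizer of $M_x$.

There are only finitely many possible stabilizers. One of them therefore occurs for a set of elements $x$ spanning $U$. The corresponding spaces $M_x$ have sum $UV$, so this stabilizer is $\C$. For these $x$ we have $A_x=\C$, and $M_x\subset UV$ has dimension $\dim U+\dim V-1$.
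\end{proof}

\subsection{A form of rank one}

We use the classification of Jordan algebras of real symmetric matrices and their representations \cite{JNW,JJ}. Such an algebra, if it contains $1$, is a product of simple algebras. The units of the factors are orthogonal projections commuting with the whole algebra. The possible factors and their irreducible real unital modules are as follows.
\begin{itemize}
\item The real symmetric $n\times n$ matrices, $n\geq1$, with the single module $\R^n$.
\item The complex or quaternionic Hermitian $n\times n$ matrices, $n\geq3$, acting on $\C^n$ or $\mathbb H^n$. These real modules are not absolutely irreducible.
\item The spin factors $\R\oplus\R^n$, $n\geq3$, in which $x^2=|x|^2$ for $x\in\R^n$, acting on irreducible modules of the real Clifford algebra. Such a module is absolutely irreducible only if $n\equiv0,1,2\pmod8$. In that case $n\geq8$, and the module has dimension $2^{\lfloor n/2\rfloor}\geq\frac85(n+1)$.
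\end{itemize}

\begin{proposition}\label{prop:jordan}
Let $\cL$ be a $\Q$-subspace of the span of the $\gamma_e^2$ that contains a form $\phi_0=\sum_{e\in\Sigma}a_e\gamma_e^2$ with all $a_e>0$. Identify each symmetric form $\phi$ with the operator $\phi_0^{-1}\phi$ on $H$. Let $\cJ$ be the smallest $\Q$-space of operators containing $\cL$ and closed under $(x,y)\mapsto xy+yx$. If
\[
 \dim\cL>\tfrac23|\Sigma|,
\]
then $\cJ$ contains an element of rank one.
\end{proposition}

\begin{proof}
Suppose that $\cJ$ has no such element. Regard $H$ as a module over the associative algebra generated by $\cL$. The generators are self-adjoint for the positive definite form $\phi_0$. Hence $H$ is semisimple and is the orthogonal sum of its isotypic components $H_\alpha$. Let $H''$ be the sum of those $H_\alpha$ that are absolutely irreducible, and let $H'$ be the sum of the others. Put
\[
 \Sigma'=\{e\in\Sigma:\gamma_e|_{H'}\neq0\},\qquad \Sigma''=\Sigma\setminus\Sigma' .
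\]
By Lemma~\ref{lem:graph}(i), we may view $\cL$ as a subspace of $\Q^\Sigma$. Let $\cL'$ and $\cL''$ be the image and kernel of its projection to $\Q^{\Sigma'}$. We will obtain a contradiction by proving
\begin{equation}\label{eq:twobounds}
 \dim\cL'\leq\tfrac23|\Sigma'|,\qquad \dim\cL''\leq\tfrac58|\Sigma''| .
\end{equation}
Orthogonals in $H_\C$ refer to the $\C$-bilinear extension of $\phi_0$.

\smallskip
\noindent\emph{Step 1: There is a submodule $U\subset H'_\C$ such that no $\gamma_e$ with $e\in\Sigma'$ vanishes on $U$ or on $V=U^\perp\subset H_\C$.}
It suffices to find, for each $H_\alpha\subset H'$, a submodule $U_\alpha\subset H_{\alpha,\C}$ such that each $\gamma_e$ that is nonzero on $H_\alpha$ is nonzero both on $U_\alpha$ and on its orthogonal in $H_{\alpha,\C}$. Write $H_\alpha$ as an orthogonal sum of $t$ copies of a simple module $M$.

If $M$ is not absolutely irreducible, choose a nonzero proper submodule in each copy of $M_\C$, and let $U_\alpha$ be their sum. The rational linear forms vanishing on a nonzero submodule of $M_\C$ form a proper submodule of the simple module $M^\vee$, and so they are zero. This applies to the chosen submodules and to their orthogonals.

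If $M$ is absolutely irreducible, then $t\geq2$. By Schur's lemma, the form on $H_\alpha=M\otimes\Q^t$ is a tensor product of nondegenerate forms. Take $U_\alpha=M\otimes\C z$ for a general $z\in\C^t$. Its orthogonal is $M\otimes z^\perp$. A given nonzero linear form on $\C^t$ vanishes neither on $z$ nor on $z^\perp$ for general $z$, so this choice works.

\smallskip
\noindent\emph{Step 2: The first bound.}
Let $\overline U,\overline V\subset\C^{\Sigma'}$ be the images of $U,V$ under $(\gamma_e)_{e\in\Sigma'}$. They have full support. Every $l\in\cL$ preserves $U$, so
\[
 0=\phi_0(lu,v)=\sum_{e\in\Sigma'}l_e\gamma_e(u)\gamma_e(v)\qquad(u\in U,\ v\in V).
\]
Thus $\dim\cL'\leq|\Sigma'|-\dim\overline U\,\overline V$. Apply Lemma~\ref{lem:kneser} to obtain a partition $\Sigma'=\coprod I_j$ and projections $U_j,V_j$. Let $\rho_j$ be the dimension of the span of the $\gamma_e$ with $e\in I_j$, and put $\phi_j=\sum_{e\in I_j}a_e\gamma_e^2$.

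The vector $(a_e)_{e\in\Sigma'}$ annihilates each summand $U_jV_j$ of $\overline U\,\overline V$. Hence $\phi_j$ vanishes on $U\times V$, and as an operator it preserves $U$ and $V$. This operator is real and self-adjoint, so it is diagonalizable. By positivity of the $a_e$, its kernel is $\bigcap_{e\in I_j}\ker\gamma_e$, first over $\Q$ and hence over $\C$. Since $V$ is dual to $H_\C/U$, we obtain
\[
 \rho_j=\rk\phi_j=\rk(\phi_j|_U)+\rk(\phi_j|_V)=\dim U_j+\dim V_j\geq2 .
\]
Lemmas~\ref{lem:kneser} and~\ref{lem:graph}(ii) now give $\dim U_jV_j\geq\rho_j-1\geq|I_j|/3$. Summing over $j$ proves the first bound in \eqref{eq:twobounds}.

\smallskip
\noindent\emph{Step 3: The second bound.}
Let $H_\alpha\subset H''$. Then $\cJ_\R$ acts on $H_{\alpha,\R}$ through a single simple factor. Suppose that this factor is an algebra of all real symmetric matrices. It has only one irreducible module, and $H_\alpha$ is an entire isotypic component. The factor therefore acts as zero on the other components. Consequently $\cJ_\R$ contains the orthogonal projection onto a rational line in $H_\alpha$. This projection is rational, so it lies in $\cJ$, contrary to our assumption.

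The factor is thus a spin factor. Its dimension is at most $\frac58\dim H_\alpha$, and $\dim H_\alpha\geq16$. An element $s+x$ of $\R\oplus\R^n$ with $x\neq0$ has eigenvalues $s\pm|x|$ with equal multiplicities. Hence every nonzero element has rank at least $8$ on $H_\alpha$. The noninvertible elements form the cone $s^2=|x|^2$, which contains no real plane.

Let $\cL''_\alpha$ be the image of $\cL''$ in $\End(H_\alpha)$. If $\dim\cL''_\alpha\geq2$, its general element is invertible. In every case, then, its general element has rank at least $\frac85\dim\cL''_\alpha$. Elements of $\cL''$ vanish on $H'$, so $\cL''$ embeds in $\prod\cL''_\alpha$. A general $l\in\cL''$ therefore has rank at least $\frac85\dim\cL''$. But $l$ is a linear combination of $|\Sigma''|$ forms of rank one. This proves the second bound in \eqref{eq:twobounds}.
\end{proof}

\section{Degenerations along subvarieties}\label{sec:degeneration}

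Let $Z\subset\cM_g[m]$ be an integral closed subvariety of dimension $d$. We show that, if $d\geq2g-1$, some degeneration of the family over $Z$ satisfies the hypothesis of Proposition~\ref{prop:jordan}. In this section we assume that $k$ is uncountable, as Subsection~\ref{ss:base} allows.

\subsection{Toroidal compactifications}

Let $X$ be a smooth projective toroidal compactification of $\cA_g[m]$ whose boundary has strict normal crossings. Let $\cG\to X$ be the semiabelian extension of the universal abelian scheme \cite[Thms.~IV.6.7 and~V.5.8]{FC}. A \emph{stratum} is a connected component of the set of points lying on a given collection of boundary components and on no others. We use two properties of $X$.
\begin{enumerate}
\item[(T1)] At a point lying on exactly $r$ boundary components, the local monodromy on the $\ell$-adic Tate module is tame and unipotent. The logarithms $N_1,\ldots,N_r$ of its $r$ standard generators are linearly independent.
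\item[(T2)] If $Y$ is a complete subvariety of a stratum, then each semiabelian variety is isomorphic to $\cG_y$ for at most countably many $y\in Y(k)$.
\end{enumerate}
Both follow from the description of the boundary charts in \cite[Ch.~IV]{FC}. In (T1), the $N_j$ are given by nonzero multiples of the generators of a smooth cone of bilinear forms on the character group of the torus. For (T2), a stratum is a torsor under a torus over a variety that classifies $\cG_y$ together with discrete data. These data are a principal polarization of the abelian quotient, a basis of the character group, and level data, so there are countably many choices for them. The projection to this variety is affine, and hence is finite on $Y$.

The two properties persist when we blow up the intersection of two boundary components and pull back $\cG$. Indeed, on the exceptional divisor two logarithms $N',N''$ are replaced by $N'+N''$ together with at most one of $N',N''$. Each new stratum maps to an old one with affine fibers. We allow $X$ to be modified in this way.

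\subsection{A maximal degeneration}

\begin{proposition}\label{prop:maximal}
There is a smooth projective variety $\overline S$ of dimension $d$, with a strict normal crossings divisor $B$ and a dominant morphism $S=\overline S\setminus B\to Z$, such that the family over $S$ extends to a stable curve over $\overline S$ and all endomorphisms of $J$ are defined over $k(S)$. Moreover, for some $r\geq0$ there are distinct components $B_1,\ldots,B_r$ of $B$ and a connected component $W$ of their intersection with the following properties.
\begin{enumerate}
\item[(a)] For every $w\in W(k)$, the forms $\phi_{B_1},\ldots,\phi_{B_r}$ on $H_w$ are a basis of the span of all $\phi_{B'}$ with $w\in B'$.
\item[(b)] On a dense open subset of $W$, each isomorphism class of generalized Jacobians occurs at no more than countably many $k$-points.
\end{enumerate}
Here $W=\overline S$ if $r=0$.
\end{proposition}

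\begin{proof}
\emph{Step 1: A flag in $X$.}
Let $Z_0\subset X$ be the closure of the image of $Z$. It has dimension $d$ by Torelli's theorem. After modifying $X$, we construct integral closed subvarieties $Z_0\supset\cdots\supset Z_r$ and distinct boundary components $D_1,\ldots,D_r$ with three properties: $\dim Z_i=d-i$; the boundary components containing $Z_i$ are exactly $D_1,\ldots,D_i$; and $Z_r$ meets no further boundary component.

Suppose that $Z_0,\ldots,Z_i$ have been found and that $Z_i$ meets a further component. Choose a prime divisor of the normalization of $Z_i$ lying over that component, and let $\nu$ be its valuation. For a boundary component $D\notin\{D_1,\ldots,D_i\}$, let $\nu(D)\geq0$ be the value of a local equation at the center of $\nu$.

If two such components satisfy $\nu(D')\geq\nu(D'')>0$, blow up $D'\cap D''$. This does not affect the generic points of $Z_0,\ldots,Z_i$, and we replace the $Z_j$ and $D_j$ by their strict transforms. The two values are replaced by $\nu(D')-\nu(D'')$ and $0$, and a component of the exceptional divisor receives the value $\nu(D'')$. The sum of all the values thus decreases and stays positive. After finitely many steps exactly one value is positive. Let $D_{i+1}$ be the corresponding component, and let $Z_{i+1}\subset Z_i$ be the center of $\nu$. It maps onto the original center, so it has dimension $d-i-1$. This completes the inductive step, and the process stops with $r\leq d$.

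\smallskip
\noindent\emph{Step 2: An alteration.}
The scheme $\cM_g[m]$ has a projective compactification carrying a stable curve \cite[2.24]{deJong}. Take the closure of $Z$ in its product with $X$, and normalize it in a finite extension of $k(Z)$ over which the endomorphisms of $J$ are defined. De Jong's theorem \cite[Thm.~4.1]{deJong} then gives $\overline S$ and $B$ as in the first assertion, together with a morphism $\tau\colon\overline S\to X$ with image $Z_0$. The preimage of the boundary of $X$ lies in $B$.

\smallskip
\noindent\emph{Step 3: Lifting the flag.}
Put $S_0=\overline S$. Suppose that $S_{i-1}$ is a connected component of $B_1\cap\cdots\cap B_{i-1}$ mapping onto $Z_{i-1}$. Choose an irreducible component $S_i$ of $S_{i-1}\cap\tau^{-1}(Z_i)$ mapping onto $Z_i$. It is a divisor in $S_{i-1}$. Let $B_i$ be a component of $\tau^{-1}(D_i)$ containing $S_i$. Since $Z_{i-1}\not\subset D_i$, the divisor $B_i$ does not contain $S_{i-1}$. Hence $B_i$ differs from the earlier components, and $S_i$ is a connected component of $B_1\cap\cdots\cap B_i$. Put $W=S_r$.

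For $j>i$ we have $Z_i\not\subset D_j$, so $B_i\not\subset\tau^{-1}(D_j)$. The matrix $(\ord_{B_i}\tau^*D_j)$ is therefore triangular with positive diagonal. For $w\in W(k)$, the point $\tau(w)$ lies on $D_1,\ldots,D_r$ and on no other boundary component. Functoriality of tame local monodromy gives
\[
 N(\phi_{B'})=\sum_{j=1}^r\ord_{B'}(\tau^*D_j)\,N_j\qquad(w\in B').
\]
Now (a) follows from (T1). Finally, $\tau^*\cG$ is the relative generalized Jacobian, by uniqueness of semiabelian extensions \cite[Prop.~I.2.7]{FC}. Since $W\to Z_r$ is generically finite, (b) follows from (T2).
\end{proof}

\subsection{The dimension of the boundary family}

Retain the notation of Proposition~\ref{prop:maximal}. Let $\Gamma$ be the dual graph of the geometric generic fiber over $W$, with invariants $H,b,\mu,\Sigma$ as in Section~\ref{sec:graphs}. If $g_v$ is the genus at the vertex $v$, then $\sum_vg_v=g-b$. Property (a) restricts the further degenerations of the curve over $W$. Since $W$ is complete, this bounds its dimension.

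\begin{proposition}\label{prop:dimW}
If $b=0$, then $d\leq2g-3$. If $b>0$, then $\dim W\leq2(g-b)+\mu-1$.
\end{proposition}

\begin{proof}
The gluing morphism attached to $\Gamma$ is finite. Hence there is a finite surjection $W'\to W$, with $W'$ integral, over which the curve is glued from stable pointed curves $C_v\to W'$. Here $C_v$ has genus $g_v$, is generically smooth, and has markings indexed by the half-edges at $v$.

\smallskip
\noindent\emph{Step 1: New nodes.}
Let $w'\in W'(k)$ lie over $w$. The graph $\Gamma_w$ is obtained from $\Gamma$ by replacing each vertex $v$ with the dual graph of $C_{v,w'}$. Call the inserted edges \emph{new}, and the edges of $\Gamma$ \emph{old}. For a new edge $e$, the function $t_e$ does not vanish identically on $W$, because $C_v$ is generically smooth. Thus $\phi_{B_1},\ldots,\phi_{B_r}$ involve only old edges. On the other hand, $\sum_{B'\ni w}\phi_{B'}$ involves every edge with a positive coefficient. By (a) and Lemma~\ref{lem:graph}(i),
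\begin{equation}\label{eq:new}
 \text{for each new edge $e$, either $\gamma_e=0$ or $\gamma_e=\pm\gamma_{e'}$ for an old edge $e'$.}
\end{equation}
In particular, no circuit consists of new edges. All fibers of $C_v$ are therefore of compact type, and $H_w=H$. If $b=0$, then (a) gives $r=0$ and $W=\overline S$, so $d\leq2g-3$ by Lemma~\ref{lem:diaz}. Assume from now on that $b>0$.

\smallskip
\noindent\emph{Step 2: Four markings.}
Fix $v$, and let $P$ be the set of half-edges at $v$ that do not belong to bridges. The blocks partition $P$ into $\mu_v$ classes, each with at least two elements. Call four distinct elements of $P$ a \emph{quartet} if they can be split into two pairs, each contained in a class. We claim that at most one of the three partitions of a quartet into pairs is ever cut out by a node of a fiber of $C_v$.

Detach the half-edges at $v$, giving each its own endpoint. Two half-edges in one class lie on a circuit of $\Gamma$, so their endpoints are connected in the resulting graph. Choose a spanning forest of this graph, and join the four endpoints of the quartet in pairs by two paths in the forest of least total length. These paths share no edge, since otherwise pairing the endpoints on each side of that edge would shorten them. They give cycles $x,y\in H$ with $\gamma_e(x)\gamma_e(y)=0$ for every old edge $e$. By \eqref{eq:new}, the same holds for every new edge of every fiber.

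A node of $C_{v,w'}$ that cuts out either of the other two partitions separates the two ends of each path. Its edge would satisfy $\gamma_e(x)\gamma_e(y)=\pm1$. This proves the claim.

\smallskip
\noindent\emph{Step 3: Forgetting markings.}
For $A\subset P$ with $2g_v-2+|A|>0$, let $Y_A\subset\overline M_{g_v,A}$ be the image of $W'$. It is complete, and its general point is a smooth curve. If $i$ belongs to a quartet contained in $A$, then
\begin{equation}\label{eq:forget}
 \dim Y_A=\dim Y_{A\setminus\{i\}} .
\end{equation}
Otherwise $Y_A$ would contain the whole fiber of the forgetful map over a general point of $Y_{A\setminus\{i\}}$, since that fiber is an irreducible curve. The marking $i$ would then collide in turn with each of the other three members of the quartet. The resulting nodes come from nodes of fibers of $C_v$ and cut out all three partitions, contrary to Step~2.

Let $\delta_v$ be the number of moduli of the smooth fibers of $C_v$ with the markings in $P$. We claim that
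\begin{equation}\label{eq:delta}
 \delta_v\leq2g_v+\max(\mu_v-1,0).
\end{equation}
In the unstable cases $(g_v,|P|)=(0,0),(0,2),(1,0)$, we have $\delta_v=0$. In the last of these we use that the $j$-invariant is regular on the complete variety $W'$. In the stable cases $\delta_v=\dim Y_P$, and if $P$ is empty we apply Lemma~\ref{lem:diaz}.

If $P$ is nonempty, choose one class. Let $A$ consist of three of its elements, or both if it has only two, and one element from each other class. Either $A=P$ or $|A|\geq3$, so $Y_A$ is defined. Every element of $P\setminus A$ forms a quartet with three elements of $A$. By \eqref{eq:forget} and Lemma~\ref{lem:diaz},
\[
 \delta_v=\dim Y_A\leq2g_v-3+|A|\leq2g_v+\mu_v-1 .
\]

\smallskip
\noindent\emph{Step 4: Conclusion.}
At a general point $w'$ of $W'$, the generalized Jacobian is an extension of $\prod_v\Pic^0(C_{v,w'})$ by the torus with character group $H_1(\Gamma,\Z)$. The extension class sends a cycle to the signed sum of the markings through which it passes. No cycle passes through a bridge. Hence the generalized Jacobian is determined by the curves $C_{v,w'}$ with the markings considered in Step~3. Since $k$ is uncountable, property (b) gives $\dim W\leq\sum_v\delta_v$. Now apply \eqref{eq:delta} and \eqref{eq:blocks}.
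\end{proof}

\begin{corollary}\label{cor:large}
If $d\geq2g-1$, then $r>\frac23|\Sigma|$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:dimW} we have $b>0$, and so $\mu\geq1$. The same proposition and Lemma~\ref{lem:graph}(iii) give
\[
 r=d-\dim W\geq2b-\mu>\tfrac23(3b-2\mu)\geq\tfrac23|\Sigma|. \qedhere
\]
\end{proof}

\section{Proof of the monodromy theorem}\label{sec:proof}

Throughout this section, $C\to S$ is a family with at least $2g-1$ moduli.

\subsection{A rank-one element and Zariski density}

The assertions to be proved in this subsection are unaffected by the changes of base in Subsection~\ref{ss:base}. We may therefore take $k$ uncountable and use the family of Proposition~\ref{prop:maximal}. Choose a point $w\in W(k)$ lying on no component of $B$ other than $B_1,\ldots,B_r$. Then $\Gamma_w=\Gamma$, and we use the maps $\iota,\pi,N$ at $w$. The next proof rests on the classical expression of a Jordan product as a double bracket.

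\begin{lemma}\label{lem:rankone}
There is a nonzero rational linear form $\lambda\in H^\vee$ with $N(\lambda^2)\in\fg$.
\end{lemma}

\begin{proof}
Let $\cL$ be the $\Q$-span of $\phi_{B_1},\ldots,\phi_{B_r}$, and let $\phi_0$ be their sum. By the choice of $w$, every edge has a positive coefficient in $\phi_0$. Corollary~\ref{cor:large} and Proposition~\ref{prop:jordan} show that $\cJ$ contains a form of rank one. This form is a nonzero multiple of some $\lambda^2$. It remains to prove that $N(\cJ)\subset\fg$.

We know that $N(\cL)\subset\fg$. Put $N_0=N(\phi_0)$. As $\fg$ is semisimple, the Jacobson--Morozov theorem gives $Y\in\fg$ with $[[N_0,Y],N_0]=2N_0$. Since $N_0^2=0$, this says that $N_0YN_0=N_0$. The map $\iota$ is injective, $\pi$ is surjective, and $\phi_0$ is invertible, so $\pi Y\iota=\phi_0^{-1}$. If $N(\phi)$ and $N(\psi)$ lie in $\fg$, then so does
\[
 [[N(\phi),Y],N(\psi)]
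 =N(\phi)YN(\psi)+N(\psi)YN(\phi)
 =N\bigl(\phi\phi_0^{-1}\psi+\psi\phi_0^{-1}\phi\bigr).
\]
Under the identification in Proposition~\ref{prop:jordan}, the form on the right is the product $xy+yx$ of the operators attached to $\phi$ and $\psi$. Hence $N(\cJ)\subset\fg$.
\end{proof}

With this element in hand we can follow \cite[\S\S3--4]{ZarhinBig} and \cite[\S6]{LW}. The rationality of $\lambda$ takes the place of their one-dimensional torus.

\begin{proposition}\label{prop:dense}
One has $\End(J)=\Z$ and $\fg=\mathfrak{sp}(V_\ell)$.
\end{proposition}

\begin{proof}
Every endomorphism of $J$ extends to the generalized Jacobian over $\overline S$ \cite[Prop.~I.2.7]{FC}. It acts on the torus at $w$, and hence on $H^\vee$, compatibly with $\iota$. It also commutes with $N(\lambda^2)$, whose image is spanned by $\iota(\lambda)$. Thus it preserves the line $\Q\lambda$, and we obtain a unital homomorphism $\End(J)\otimes\Q\to\Q$. The source is a division algebra by Proposition~\ref{prop:simple}, so it equals $\Q$. Hence $\End(J)=\Z$.

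Descend the family to a field finitely generated over $\F_p$. Let $G\subset\GSp(V_\ell)$ be the identity component of the Zariski closure of the arithmetic monodromy. It normalizes $\fg$. Over any field finitely generated over $\F_p$, the rational Tate module of an abelian variety is semisimple, and its commutant is spanned by endomorphisms. These are theorems of Zarhin and Mori \cite[Thms.~1.2 and~1.4]{ZarhinFinite}. Applied over a finite extension on which the Zariski closure is connected, they show that $G$ acts absolutely irreducibly.

Extend scalars to $\overline{\Q}_\ell$. For vectors $u,v$, put
\[
 N_u(x)=\langle x,u\rangle u,\qquad M_{u,v}(x)=\langle x,u\rangle v+\langle x,v\rangle u .
\]
An element of rank one in $\mathfrak{sp}(V_\ell)$ is a multiple of some $N_z$. By Lemma~\ref{lem:rankone}, we thus have $N_u\in\fg$ for all $u$ in a nonzero orbit $O$ of $G$. This orbit is irreducible and spans the representation, so the pairs with $\langle v,u\rangle\neq0$ are dense in $O\times O$. Since $[N_u,N_v]=\langle v,u\rangle M_{u,v}$, it follows that $M_{u,v}\in\fg$ for all $u,v\in O$. By bilinearity this holds for all $u,v$, and these operators span the symplectic Lie algebra.
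\end{proof}

\subsection{Openness at each prime}

We return to the original family over an arbitrary algebraically closed field $k$. For every prime $\ell$, let $\Pi_\ell$ be the image of $G_K$ in $\GL(T_\ell)$. It is a compact $\ell$-adic Lie group.

\begin{lemma}\label{lem:ell}
For $\ell\neq p$, the group $\Pi_\ell$ is open in $\Sp(T_\ell)$. Equality holds for all but finitely many $\ell$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:dense}, $\Pi_\ell$ is Zariski dense in $\Sp(V_\ell)$. Its $\ell$-adic Lie algebra is therefore a nonzero ideal of the simple algebra $\mathfrak{sp}(V_\ell)$, which proves openness.

By \cite[Thms.~1.1 and~1.2]{CHT}, there is a connected finite \'etale cover of $S$ with the following property. For all large $\ell$, the preimage of its monodromy image in the simply connected cover of the Zariski closure is a hyperspecial maximal compact subgroup. Here the Zariski closure is $\Sp(V_\ell)$, which is simply connected. So $\Pi_\ell$ contains a maximal compact subgroup of $\Sp(V_\ell)$ and must equal $\Sp(T_\ell)$.
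\end{proof}

\begin{lemma}\label{lem:p}
The group $\Pi_p$ is open in $\GL(T_p)$.
\end{lemma}

\begin{proof}
Let $f$ be the rank of $T_p$; we may assume $f>0$. Shrink $S$ so that the Newton polygon is constant. The groups $H^1(C_s,\Z_p)$ then form a lisse sheaf whose generic stalk is dual to $T_p$.

Suppose first that $k=\overline\F_p$, and descend the family to a finite field. The first crystalline cohomology $\mathcal E$ comes from an overconvergent $F$-isocrystal $\mathcal E^\dagger$ \cite{Etesse}, which is a companion of the first $\ell$-adic cohomology. The geometric monodromy groups of semisimple companions have the same dimension \cite[\S4.3]{DA1}. The geometric monodromy group of $\mathcal E^\dagger$ lies in $\Sp_{2g}$ and maps onto that of its semisimplification. By Proposition~\ref{prop:dense}, it equals $\Sp_{2g}$.

By the parabolicity theorem \cite[Thm.~1.1.1]{DA2}, the geometric monodromy group of $\mathcal E$ is the stabilizer in $\Sp_{2g}$ of the slope filtration. This filtration is self-dual, so its stabilizer acts on the unit-root part through all of $\GL_f$. By Crew's comparison for unit-root $F$-isocrystals \cite[\S3]{Crew}, the group $\Pi_p$ is Zariski dense in $\GL_f$. Its Lie algebra is thus an ideal of $\mathfrak{gl}_f$. This ideal has nonzero trace, since $\det\Pi_p$ is infinite. If $f\geq2$ it is noncentral, since the image of $\Pi_p$ in $\mathrm{PGL}_f$ is infinite. Hence it is $\mathfrak{gl}_f$.

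For general $k$, spread the family out, with constant $p$-rank, over a smooth morphism $\mathcal S\to T$ with geometrically integral fibers. Here $T$ is the spectrum of a smooth finitely generated $\overline\F_p$-subalgebra of $k$. Choose a closed point $t$ for which the family over $\mathcal S_t$ still has at least $2g-1$ moduli. Let $T'$ be the strict henselization of $T$ at $t$. A connected finite \'etale cover of $\mathcal S_{T'}$ is integral and has a section over $T'$, by Hensel's lemma. Its generic fiber is therefore geometrically connected. It follows that $\pi_1(S)\to\pi_1(\mathcal S_{T'})$ is surjective. Thus $\Pi_p$ contains a conjugate of the monodromy image of $\mathcal S_t$, which is open.
\end{proof}

\subsection{Monodromy of families dominating a subvariety}

\begin{theorem}[Open monodromy]\label{thm:main}
Let $k$ be algebraically closed of characteristic $p>0$, and let $g\geq2$. If a family of curves of genus $g$ over $k$ has at least $2g-1$ moduli, then $\End(J)=\Z$, and the image $\Pi$ of $G_K$ in $\GL(T_p)\times\prod_{\ell\neq p}\Sp(T_\ell)$ is open.
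\end{theorem}

\begin{proof}
The first assertion is in Proposition~\ref{prop:dense}. For the second we use the standard argument with Goursat's lemma. Each $\Pi_\ell$ has only finitely many isomorphism classes of composition factors. By Lemma~\ref{lem:ell}, we can thus choose $\ell_0>\max(p,3)$ such that, for $\ell>\ell_0$, one has $\Pi_\ell=\Sp(T_\ell)$ and the group $\mathrm{PSp}_{2g}(\F_\ell)$ is not a composition factor of any $\Pi_{\ell'}$ with $\ell'\neq\ell$. Since $\Sp(T_\ell)$ is perfect for these $\ell$, this group is its only finite simple quotient. Goursat's lemma gives
\[
 \Pi=\Pi'\times\prod_{\ell>\ell_0}\Sp(T_\ell),
\]
where $\Pi'$ is the projection of $\Pi$ to the factors with $\ell\leq\ell_0$.

The elements of $\Pi'$ acting trivially on $T_\ell/\ell T_\ell$ for all $\ell\leq\ell_0$ form an open subgroup of $\Pi'$. This subgroup lies in a product of pro-$\ell$ groups for distinct primes, so it is the product of its projections. Those projections are open by Lemmas~\ref{lem:ell} and~\ref{lem:p}.
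\end{proof}

\begin{corollary}[The optimal codimension]\label{cor:main}
Let $n\geq0$, and let $\cM$ be $\cM_{g,n}$ or a connected finite \'etale cover of it. If a smooth integral $k$-variety $E$ dominates an integral closed substack of $\cM$ of codimension at most $g-2$, then $\pi_1(E)$ has open image in $\prod_{\ell\neq p}\Sp_{2g}(\Z_\ell)$. There is an integral closed substack of codimension $g-1$ over which the monodromy is not Zariski dense for any $\ell\neq p$.
\end{corollary}

\begin{proof}
The morphism $\cM\to\cM_g$ is smooth and surjective of relative dimension $n$. The family over $E$ therefore has at least $(3g-3)-(g-2)=2g-1$ moduli. The action of $G_{k(E)}$ on the prime-to-$p$ Tate modules factors through $\pi_1(E)$, so Theorem~\ref{thm:main} proves the first assertion.

For the second, take the closure in $\cM_g$ of the image of the family in Lemma~\ref{lem:sharp}, and choose a component of its preimage in $\cM$. This component has codimension $g-1$. A subgroup of finite index in the monodromy of any family dominating it preserves the Tate module of an elliptic curve in $J$. Hence the monodromy is not Zariski dense in $\Sp_{2g}$.
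\end{proof}

\end{document}
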